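# The mass-lumped midpoint scheme for thermal micromagnetics: continuum limit of the Landau–Lifshitz–Gilbert equation with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Landau–Lifshitz–Gilbert equation for a ferromagnetic wire at positive temperature. The physically correct thermal field is white in space and time, so the energy is infinite and the equation is a singular quasilinear stochastic PDE. We prove that the mass-lumped midpoint scheme, without any counterterm, converges in law to a continuous Markov process that leaves the Gibbs measure invariant. We characterize the limit as the unique energy solution of the equation. The result is global in time and holds for every temperature and every positive damping. It assumes an initial law with bounded density with respect to the Gibbs measure and a polynomial coupling of time-step size and mesh size. The main step is to show that weak and strong derivatives coincide for a Sobolev space over the paths of the spherical Brownian motion.

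## 1. Introduction

### 1.1. Energetics and thermal equilibrium of a ferromagnetic wire

After rescaling, the state of a thin ferromagnetic wire is a unit vector field $m\colon\Omega\to\mathbb S^2$ on $\Omega=(0,1)$, with energy
$$
\mathcal E(m)=\tfrac12\|\partial_xm\|^2+V(m),\qquad V(m)=-\tfrac12\langle\mathcal Km,m\rangle-\langle h_{\rm ext},m\rangle. \tag{1.1}
$$
The first term is the exchange energy. The bounded self-adjoint operator $\mathcal K$ on $L^2(\Omega;\mathbb R^3)$ accounts for anisotropy and stray field, and $h_{\rm ext}\in L^2(\Omega;\mathbb R^3)$ is the applied field.

At temperature $\vartheta>0$, equilibrium is described by the Gibbs measure, formally proportional to $e^{-\mathcal E/\vartheta}$. Under this measure, $x\mapsto m(x)$ behaves like a Brownian motion on the sphere. Typical states are thus continuous and have infinite energy.

### 1.2. The thermal field

Following Brown [Bro63], thermal agitation is modeled by a random field in the Landau–Lifshitz–Gilbert equation (LLG):
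$$
\partial_tm=-m\times\big(h_{\rm eff}(m)+\sigma\dot W\big)+\alpha\,m\times\partial_tm,\qquad \sigma=\sqrt{2\alpha\vartheta}. \tag{1.2}
$$
Here $h_{\rm eff}=-\delta\mathcal E/\delta m$ includes natural boundary conditions, $\alpha>0$ is the damping, and the noise is meant in the Stratonovich sense. For the Gibbs measure to be invariant, $\dot W$ must be white in space as well as in time.

Equation (1.2) then has no classical meaning. The damping produces the term $|\partial_xm|^2m$, which is infinite, and so is the Itô correction. Moreover, the precession makes the principal part depend on $m$.

### 1.3. The stochastic equation and its numerical integration

For spatially regular noise, martingale solutions were constructed in [BGJ13], and a pathwise theory in one dimension is given in [GH23]. The mass-lumped midpoint scheme of [BP06] was extended to this setting in [BBNP14a]. A different time discretization is studied in [AdBH14], and a convergence rate for the midpoint scheme was recently obtained in [Soe26].

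This theory rests on bounds for the energy, which fail for white noise. Simulations nevertheless use independent noise at each node, and one would like to know whether they have a limit as the mesh is refined; see [KRV05, BBNP14b] for background. To our knowledge, neither the solvability of (1.2) nor the convergence of a scheme was known, even in one dimension.

The closest results concern the equation without precession, which is semilinear and reversible. A local solution theory by regularity structures is developed in [BGHZ22]. In [RWZZ20], a process is constructed from a symmetric Dirichlet form on path space, and its relation to finite-dimensional approximations is derived heuristically.

### 1.4. Contributions

We prove that (1.2) has a unique energy solution and that the mass-lumped midpoint scheme converges to it.

Our starting point is the structure exploited by Di Fratta, Pfeiler, Praetorius, and Ruggeri [DPPR22], building on [BP06]. With mass lumping, the cross product acts node by node, so that the unit-length constraint and the energy balance hold exactly. At positive temperature, the same structure gives an exact integration-by-parts identity for the discrete Gibbs measure (Lemma 5.1). It bounds the precession by the dissipation uniformly in the mesh size, and it replaces the energy estimate.

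The main difficulty is that limits of discrete observables are only weakly differentiable, whereas uniqueness needs approximability by smooth observables. Proposition 4.3 closes this gap. We condition on the values of $m$ on a grid, control the resulting energy by a bootstrap over dyadic scales, and average over all translates of the grid.

Several tools are borrowed. Energy solutions come from the theory of the KPZ equation [GJ14, GP20]. Conditioning on finitely many coordinates is a classical approach to Markov uniqueness [RZ92], and the covariance formula (4.6) is of the type used in [GOVW09]. We also use the forward–backward decomposition of [LZ88] and a coupling by feedback control as in [Hai02, KS20].

### 1.5. Outline

Section 2 defines solutions of (1.2). Section 3 introduces the schemes and states the results. Section 4 analyzes the Gibbs measure. Sections 5 and 6 contain the proofs for the semi-discrete and the fully discrete scheme.

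### 1.6. Notation

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $\mathbf L^2=L^2(\Omega;\mathbb R^3)$. The closed unit ball of $C(\overline\Omega;\mathbb R^3)$ is denoted by $\mathbb X$. We set $[u]_\times v=u\times v$ and $\gamma=(1+\alpha^2)^{-1}$. For a function of $(u_j)_j\in(\mathbb S^2)^n$, let $R_j=u_j\times\nabla_j$. Then $|R_jf|$ is the length of the spherical gradient in $u_j$, and $R_j\cdot R_j=\Delta_j$ is the spherical Laplacian. Constants $C$ may change from line to line and never depend on discretization parameters.

## 2. Problem formulation

For $u\in\mathbb R^3$, define the smooth matrix field $\Sigma(u)=-(I-\alpha[u]_\times)^{-1}[u]_\times$. If $|u|=1$, then
$$
\Sigma(u)v=-\gamma\big(u\times v+\alpha\,u\times(u\times v)\big),\qquad |\Sigma(u)v|^2=\gamma|u\times v|^2. \tag{2.1}
$$
Formally, (1.2) reads $\partial_tm=\Sigma(m)(h_{\rm eff}(m)+\sigma\dot W)$.

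Let $\nu$ be the law on $\mathbb X$ of the Brownian motion $x\mapsto m(x)$ on $\mathbb S^2$ with generator $\frac\vartheta2\Delta_{\mathbb S^2}$ and uniform initial distribution. The *Gibbs measure* is the probability measure $\mu\propto e^{-V/\vartheta}\nu$. Its density is bounded above and below.

Let $\mathcal C$ consist of all differentiable functions $F\colon C(\overline\Omega;\mathbb R^3)\to\mathbb R$ whose derivative is represented by a continuous map $m\mapsto F'(m)\in\mathbf L^2$, with $F$ and $F'$ bounded on $\mathbb X$. This algebra separates points, so it is dense in $L^2(\mu)$. We set
$$
\mathcal DF(m)=m\times F'(m),\qquad \|F\|_{\mathbb D}^2=\mathbb E_\mu\big[F^2+\|\mathcal DF\|^2\big].
$$
The completion $\mathbb D$ of $\mathcal C$ embeds into $L^2(\mu)$; see Section 4.1. Hence $L^2(\mu)$ is dense in the dual space $\mathbb D^*$.

Applying the formal generator of (1.2) to $F$, multiplying by $-G$, and integrating by parts with respect to $\mu$, one obtains the bilinear form
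$$
\mathfrak a(F,G)=\gamma\vartheta\,\mathbb E_\mu\langle\alpha\,\mathcal DF+m\times\mathcal DF,\ \mathcal DG\rangle. \tag{2.2}
$$
Lemma 5.1 is the rigorous version of this computation on the mesh. The form is bounded on $\mathbb D$, and $\mathfrak a(F,F)=\alpha\gamma\vartheta\,\mathbb E_\mu\|\mathcal DF\|^2$.

We define $\mathcal L\colon\mathbb D\to\mathbb D^*$ by $\mathcal LF=-\mathfrak a(F,\cdot)$. By the Lax–Milgram lemma, $\lambda-\mathcal L$ is an isomorphism for every $\lambda>0$. By the Hille–Yosida theorem, the part of $\mathcal L$ in $L^2(\mu)$ generates a strongly continuous contraction semigroup $e^{t\mathcal L}$.

**Definition 2.1.** A continuous $\mathbb X$-valued process $(m(t))_{t\ge0}$ is an *energy solution* of (1.2) if the following conditions hold.

(i) There is $K>0$ such that the law of $m(t)$ is at most $K\mu$ for all $t$. In particular, $|m|=1$.

(ii) For every $T>0$, there is $C_T>0$ such that
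$$
\mathbb E\Big|\int_0^tG(m(s))\,ds\Big|^2\le C_T\|G\|_{\mathbb D^*}^2\qquad\text{for all }t\le T\text{ and }G\in L^2(\mu).
$$
The time integral therefore extends by continuity to all $G\in\mathbb D^*$.

(iii) For all $F\in\mathcal C$, the process
$$
M^F(t)=F(m(t))-F(m(0))-\int_0^t\mathcal LF(m(s))\,ds
$$
is a martingale in the filtration generated by $m$.

**Remark 2.2.** (i) For $F(m)=\langle m,\phi\rangle$, condition (iii) is the weak form of (1.2). Condition (ii) gives a meaning to the singular drift after integration in time.

(ii) The Dzyaloshinskii–Moriya interaction replaces $\partial_xm$ in (1.1) by $\partial_xm-d\times m$ for some $d\in\mathbb R^3$. The substitution $m(x)=\exp(x[d]_\times)\widetilde m(x)$ removes it. It preserves cross products, white noise, and the form of $V$. Our results thus cover chiral wires, with the scheme applied to $\widetilde m$.

## 3. Numerical algorithms and main results

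### 3.1. Preliminaries

Let $h=1/N$ and $x_j=jh$ for $0\le j\le N$. Let $\varphi_j$ be the nodal hat functions and $\beta_j=\int_\Omega\varphi_j\in\{h/2,h\}$. We denote by $S_h$ the space of continuous piecewise affine vector fields and write $u_j=u(x_j)$. We use
$$
\mathcal M_h=\{u\in S_h:|u_j|=1\text{ for all }j\},\qquad
\langle u,v\rangle_h=\sum_j\beta_j\,u_j\cdot v_j,
$$
with norm $\|\cdot\|_h$. Note that $\mathcal M_h\simeq(\mathbb S^2)^{N+1}$ is a subset of $\mathbb X$.

For a functional $v$ on $S_h$, define $P_hv\in S_h$ by $\langle P_hv,\phi_h\rangle_h=\langle v,\phi_h\rangle$ for all $\phi_h\in S_h$. The discrete effective field is $H_h(u)=P_hh_{\rm eff}(u)$. It is affine in $u$, and
$$
\|H_h(u)\|_\infty\le Ch^{-2}\ \text{ if }\|u\|_\infty\le1,\qquad
\|H_h(u)-H_h(v)\|_\ast\le Ch^{-2}\|u-v\|_\ast \tag{3.1}
$$
for both norms $\ast\in\{h,\infty\}$.

The discrete white noise is $W_h=\sum_jW_j\varphi_j$, where the $\beta_j^{1/2}W_j$ are independent standard Brownian motions in $\mathbb R^3$. The discrete Gibbs measure $\mu_h$ is the probability measure on $\mathcal M_h$ with density proportional to $e^{-\mathcal E/\vartheta}$ with respect to the surface measure.

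Throughout, $\rho\colon\mathbb X\to[0,\infty)$ is bounded and Borel with $\int\rho\,d\mu=1$. For the schemes, we also assume that $\rho$ is $\mu$-almost everywhere continuous. The discrete initial datum $m_h^0$ is independent of $W_h$ and has a law proportional to $\rho\mu_h$. Examples are the equilibrium conditioned to a neighborhood of a given magnetization, and the equilibrium for a different applied field.

### 3.2. Semi-discrete scheme

Mass lumping turns (1.2) into the Stratonovich system
$$
dm_j=\Sigma(m_j)\big(H_h(m)_j\,dt+\sigma\circ dW_j\big),\qquad 0\le j\le N. \tag{3.2}
$$
Its coefficients are smooth and tangent to the compact manifold $\mathcal M_h$. Hence it has a unique global solution $m_h$ with $m_h(0)=m_h^0$. The following theorem is proved in Section 5.

**Theorem 3.1.** *Let $\alpha,\vartheta>0$.*

*(i) There exists an energy solution $m$ of (1.2) with initial law $\rho\mu$, and it is unique in law. It is a Markov process with transition semigroup $e^{t\mathcal L}$, and it is stationary if $\rho=1$. Almost surely, it is locally Hölder continuous with every exponent below $1/4$ in $t$ and below $1/2$ in $x$.*

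*(ii) Let $\phi\in\mathbf L^2$ and $F(m)=\langle m,\phi\rangle$. Then*
$$
M^F(t)^2-\sigma^2\gamma\int_0^t\|m(s)\times\phi\|^2\,ds
$$
*is a martingale. Thus $M^F$ has the quadratic variation of $\sigma\int\langle\Sigma(m)\,dW,\phi\rangle$ for a space-time white noise $\dot W$.*

*(iii) As $h\to0$, the whole family $m_h$ converges in law to $m$ in $C([0,T]\times\overline\Omega;\mathbb R^3)$, for every $T>0$.*

### 3.3. Midpoint scheme

Let $k>0$ and $t_i=ik$. We write $u^{i+1/2}=(u^{i+1}+u^i)/2$, $d_tu^{i+1}=(u^{i+1}-u^i)/k$, and $W_h^i=W_h(t_i)$. The following algorithm is the scheme of [BP06, BBNP14a, DPPR22], driven by white noise.

**Algorithm 3.2** (midpoint scheme with thermal field).

*Input:* $m_h^0\in\mathcal M_h$.

*Loop:* For $i=0,1,\dots$, find $m_h^{i+1}\in S_h$ such that, for all $\phi_h\in S_h$,
$$
\langle d_tm_h^{i+1},\phi_h\rangle_h
=-\big\langle m_h^{i+1/2}\times\big(H_h(m_h^{i+1/2})+\sigma d_tW_h^{i+1}\big),\phi_h\big\rangle_h
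+\alpha\langle m_h^{i+1/2}\times d_tm_h^{i+1},\phi_h\rangle_h. \tag{3.3}
$$

*Output:* The function $m_{hk}$ that is piecewise affine in time with $m_{hk}(t_i)=m_h^i$.

The following theorem is proved in Section 6.

**Theorem 3.3.** *(i) There is $c_0>0$ such that, if $k\le c_0h^2$, then (3.3) has a unique solution for every realization of the noise. It belongs to $\mathcal M_h$ and is adapted to the noise.*

*(ii) If $h\to0$ and $k=o(h^5)$, then $m_{hk}$ converges in law in $C([0,T]\times\overline\Omega;\mathbb R^3)$ to the energy solution with initial law $\rho\mu$, for every $T>0$.*

**Remark 3.4.** (i) We do not treat a prescribed deterministic initial datum, and we obtain no rate. The exponent $5$ comes from the proof and is probably not sharp.

(ii) We make no claim in space dimension $n\ge2$. There, the scheme is a spin system whose effective temperature $\vartheta h^{2-n}$ does not tend to zero, and simulations are known to depend on the mesh [GK03].

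## 4. Analysis of the Gibbs measure

### 4.1. Integration by parts

Let $\nu_h$ be the measure $\mu_h$ for $V=0$, so that $\mu_h\propto e^{-V/\vartheta}\nu_h$. Under $\nu_h$, the nodal values form a stationary Markov chain with uniform marginals. Given $m_0,\dots,m_j$, the law of $d_j=m_{j+1}-m_j$ is invariant under rotations about $m_j$. Moreover, $|d_j|^2/(2\vartheta h)$ is a standard exponential variable conditioned to be at most $2/(\vartheta h)$. The conditional moments therefore satisfy
$$
\mathbb E\,d_j=-(\vartheta h+O(h^2))m_j,\quad
\mathbb E[d_j\otimes d_j]=\vartheta h(I-m_j\otimes m_j)+O(h^2),\quad
\mathbb E|d_j|^p\le C_ph^{p/2}.
$$
The diffusion approximation for Markov chains [SV79, Section 11.2] gives $\nu_h\to\nu$ weakly on $\mathbb X$, and hence $\mu_h\to\mu$. By Skorokhod's theorem, we may fix random variables $\mathbf m_h\sim\nu_h$ and $\mathbf m\sim\nu$ with $\mathbf m_h\to\mathbf m$ in $\mathbb X$ almost surely, along any given sequence $h\to0$.

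For $\xi\in H^1(\Omega;\mathbb R^3)$, define
$$
B_h(\xi)=\sum_{j<N}\frac{\xi_{j+1}-\xi_j}{h}\cdot(m_j\times m_{j+1}),\qquad
B(\xi)=\int_0^1\xi'\cdot(m\times dm),
$$
where the latter is an Itô integral in $x$ under $\nu$. A direct computation shows that $B_h(\xi)$ is the derivative of the exchange energy along the vector field $\partial_\xi^h=\sum_j\xi_j\cdot R_j$.

The terms $m_j\times m_{j+1}$ are martingale differences. For $2\le p<\infty$, Burkholder's inequality gives
$$
\|m(x)-m(x')\|_{L^p(\nu_h)}\le C_p|x-x'|^{1/2},\qquad \|B_h(\xi)\|_{L^p(\nu_h)}\le C_p\|\xi'\|. \tag{4.1}
$$
Applied to the sum $\sum_{j=a}^{b-1}(m_j-m_a)\times d_j$, it also gives
$$
\Big\|\sum_{j=a}^{b-1}m_j\times m_{j+1}-m_a\times m_b\Big\|_{L^p(\nu_h)}\le C_p(x_b-x_a). \tag{4.2}
$$
The same estimates hold under $\nu$, with Itô integrals in place of sums.

**Lemma 4.1.** *If $\xi\in C^2(\overline\Omega;\mathbb R^3)$, then $B_h(\xi)(\mathbf m_h)\to B(\xi)(\mathbf m)$ in $L^2(\mathbb P)$.*

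*Proof.* Consider the bounded continuous function
$$
B^n(m)=\sum_{i<n}\xi'(i/n)\cdot\big(m(i/n)\times m((i+1)/n)\big).
$$
We compare it with $B_h(\xi)$. Moving the points $i/n$ to nearest nodes costs $O(h^{1/2})$ for fixed $n$. Freezing the difference quotients of $\xi$ on each of the $n$ blocks costs $O(1/n+h)$.

The remaining error on each block is a bounded multiple of the expression in (4.2). By rotational symmetry, it has mean zero given the past. These errors are therefore orthogonal, and
$$
\limsup_{h\to0}\|B_h(\xi)-B^n\|_{L^2(\nu_h)}\le Cn^{-1/2}.
$$
Likewise, $\|B(\xi)-B^n\|_{L^2(\nu)}\le Cn^{-1/2}$. Since $B^n(\mathbf m_h)\to B^n(\mathbf m)$ boundedly, the claim follows. ∎

For $G(m)=g(m(z_1),\dots,m(z_r))$ with smooth $g$, set $\partial_\xi G=\sum_i\xi(z_i)\cdot R_ig$. We call $Z\in L^2(\nu;\mathbf L^2)$ a *weak gradient* of $F\in L^2(\nu)$ if
$$
\mathbb E_\nu\big[G\langle Z,\xi\rangle+F\,\partial_\xi G\big]=\vartheta^{-1}\mathbb E_\nu[F\,G\,B(\xi)] \tag{4.3}
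$$
for all such $G$ and all $\xi\in H^1(\Omega;\mathbb R^3)$. The products $G\xi$ span a dense subspace of $L^2(\nu;\mathbf L^2)$, so weak gradients are unique.

For $F\in C^1(\mathcal M_h)$, define $(\mathcal D_hF)_j=\beta_j^{-1}R_jF$. We identify nodal vectors with functions that are constant on the cells $(x_j-h/2,x_j+h/2)\cap\Omega$. Then $\langle\cdot,\cdot\rangle_h$ is the scalar product of $\mathbf L^2$. For $F\in\mathcal C$, we have $(\mathcal D_hF)_j=m_j\times(P_hF')_j$, and hence
$$
\mathcal D_hF(u_h)\to\mathcal DF(u)\ \text{ in }\mathbf L^2\quad\text{whenever }u_h\in\mathcal M_h\text{ and }u_h\to u\text{ in }\mathbb X. \tag{4.4}
$$

**Lemma 4.2.** *Let $F_h\in C^1(\mathcal M_h)$ be uniformly bounded. Suppose that $F_h(\mathbf m_h)\rightharpoonup\widehat F$ in $L^2(\mathbb P)$ and $\mathcal D_hF_h(\mathbf m_h)\rightharpoonup\widehat Z$ in $L^2(\mathbb P;\mathbf L^2)$. Then $F=\mathbb E[\widehat F\mid\mathbf m]$ is bounded and has the weak gradient $Z=\mathbb E[\widehat Z\mid\mathbf m]$.*

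*Proof.* The vector field $\partial_\xi^h$ is divergence-free on $\mathcal M_h$. Hence
$$
\mathbb E_{\nu_h}\big[G\langle\mathcal D_hF_h,\xi\rangle_h+F_h\,\partial_\xi^hG\big]=\vartheta^{-1}\mathbb E_{\nu_h}[F_hG\,B_h(\xi)].
$$
Let $\xi\in C^2$. Then $G(\mathbf m_h)\to G(\mathbf m)$ and $\partial_\xi^hG(\mathbf m_h)\to\partial_\xi G(\mathbf m)$ boundedly. By Lemma 4.1, each term pairs a weakly convergent factor with a strongly convergent one whose limit is a function of $\mathbf m$. This proves (4.3) for $\xi\in C^2$. Both sides are continuous in $\xi\in H^1$. ∎

By (4.4) and Lemma 4.2, every $F\in\mathcal C$ has the weak gradient $\mathcal DF$. Since (4.3) is stable under $L^2$ limits, $\mathcal D$ is closable. Thus $\mathbb D\subset L^2(\mu)$, and every $F\in\mathbb D$ has the weak gradient $\mathcal DF$.

### 4.2. Weak and strong gradients coincide

**Proposition 4.3.** *If $F\in L^\infty(\nu)$ has a weak gradient $Z$, then $F\in\mathbb D$ and $\mathcal DF=Z$.*

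We use three standard facts.

(a) The transition density $p_t$ of the Brownian motion is smooth and positive. For $t\le1$ and $\operatorname{dist}(a,c)\le1$, it is comparable to $t^{-1}\exp(-\operatorname{dist}(a,c)^2/(2\vartheta t))$ up to fixed constants [Hsu02, Section 5.1].

(b) Let $K\subset\mathbb S^2$ be a geodesically convex cap and $\nabla^2\Psi\ge\lambda>0$ on $K$. Then the probability measure proportional to $e^{-\Psi}1_K$ satisfies the Poincaré inequality with constant $1/\lambda$ [KM17]. A comparable density changes this constant only by a bounded factor.

(c) The variance of a function of independent variables is at most the sum of its expected variances in the single variables (Efron–Stein inequality).

*Proof of Proposition 4.3.* Assume that $|F|\le1$. Expectations are taken under $\nu$. Constants may depend on $\mathbb E\|Z\|^2$, but not on the shift $s$ introduced next.

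Fix $s\in\mathbb R$. For $\ell\ge1$, let $n=2^\ell$ and $\delta=1/n$. Let $z_0<\dots<z_{n-1}$ be the points of $(s+\delta\mathbb Z)\cap[0,1)$. These grids are nested in $\ell$. The vector $y=(m(z_i))_i$ has a smooth positive density $p\propto\prod_ip_\delta(y_i,y_{i+1})$, which does not depend on $s$. Define
$$
f_\ell(y)=\mathbb E[F\mid y],\qquad v_\ell=\mathbb E|F-f_\ell|^2,\qquad e_\ell=\delta^{-1}\sum_i\mathbb E|R_if_\ell|^2.
$$
Since the paths are continuous, martingale convergence gives $v_\ell\to0$.

*Step 1. We show that $f_\ell\in H^1((\mathbb S^2)^n)$ and*
$$
e_\ell\le C(1+\delta^{-5/4}v_\ell). \tag{4.5}
$$
Let $\chi_i$ be the hat functions of the grid, extended as constants on $[0,z_0]$ and $[z_{n-1},1]$. Then $\sum_i\chi_i=1$ and $\int\chi_i\le2\delta$. Set $A_i=\int_{z_i}^{z_{i+1}}m\times dm$ for $0\le i\le n-2$, and $A_{-1}=A_{n-1}=0$. For $\omega\in\mathbb R^3$, we have $B(\chi_i\omega)=\omega\cdot b_i$ with $b_i=(A_{i-1}-A_i)/\delta$.

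We use (4.3) with $\xi=\chi_i\omega$ and $G=g(y)$, first for $(F,Z)$ and then for $(1,0)$. In the sense of distributions, this gives
$$
R_i(f_\ell p)=p\,\mathbb E\Big[\int_\Omega\chi_iZ-\vartheta^{-1}Fb_i\,\Big|\,y\Big],\qquad R_ip=-\vartheta^{-1}p\,\mathbb E[b_i\mid y].
$$
Therefore
$$
R_if_\ell=\mathbb E\Big[\int_\Omega\chi_iZ\,\Big|\,y\Big]-\frac{c_{i-1}-c_i}{\vartheta\delta},\qquad c_i=\mathbb E[(F-f_\ell)A_i\mid y]. \tag{4.6}
$$
For the first term, the Cauchy–Schwarz inequality yields $\delta^{-1}\sum_i|\int\chi_iZ|^2\le2\|Z\|^2$.

For the second term, the Markov property shows that the $A_i$ are independent given $y$. Bessel's inequality, applied to each component, gives
$$
\sum_i|c_i|^2\le3q\,\mathbb E[|F-f_\ell|^2\mid y],\qquad q=\max_{0\le i\le n-2}\mathbb E\big[|A_i-y_i\times y_{i+1}|^2\mid y\big].
$$
The continuous version of (4.2) implies $\mathbb Eq^9\le Cn\delta^{18}=C\delta^{17}$. Hence
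$$
\mathbb E\big[q\,1_{\{q>\delta^{7/4}\}}\big]\le\delta^{-14}\,\mathbb Eq^9\le C\delta^3.
$$
The conditional variance of $F$ is at most $1$, so $\mathbb E\sum_i|c_i|^2\le C(\delta^{7/4}v_\ell+\delta^3)$. Inserting this into (4.6) proves (4.5).

*Step 2. We show that*
$$
v_\ell-v_{\ell+1}\le C\delta^2(1+e_{\ell+1}). \tag{4.7}
$$
The left-hand side equals $\mathbb E\operatorname{Var}(f_{\ell+1}\mid y)$. Given $y$, the values of $m$ at the $n$ new grid points are independent. A new value $c$ with neighboring values $a,b$ has a law $\lambda$ with density proportional to $p_{\delta/2}(a,c)\,p_{\delta/2}(c,b)$. For the one new point with a single neighbor, the second factor is absent and the argument is the same.

Suppose that $\operatorname{dist}(a,b)\le1/4$, and let $K$ be the cap of radius $1/4$ about $a$. By (a), the density on $K$ is comparable to a multiple of $e^{-\Psi}$, where
$$
\Psi(c)=\big(\operatorname{dist}(a,c)^2+\operatorname{dist}(b,c)^2\big)/(\vartheta\delta).
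$$
Both distances are at most $1/2$ on $K$, so $\nabla^2\Psi\ge1/(C\delta)$ there. By (b), every $f\in H^1(\mathbb S^2)$ with $|f|\le1$ satisfies
$$
\operatorname{Var}_\lambda f\le C\delta\int|Rf|^2\,d\lambda+4\lambda(\mathbb S^2\setminus K).
$$
If $\operatorname{dist}(a,b)>1/4$, we bound the variance by $1$.

By (4.1) with $p=6$, the events $\operatorname{dist}(a,b)>1/4$ and $c\notin K$ have probability at most $C\delta^3$. Summing over the $n$ new points by (c), we obtain
$$
v_\ell-v_{\ell+1}\le C\delta\sum_i\mathbb E|R_if_{\ell+1}|^2+C\delta^2,
$$
which gives (4.7).

*Step 3. Bootstrap.* Suppose that $e_\ell\le C\delta^{-r}$ for all $\ell$, where $0\le r<2$. Summing (4.7) over all finer levels gives $v_\ell\le C\delta^{2-r}$. Then (4.5) gives $e_\ell\le C(1+\delta^{3/4-r})$.

Since $v_\ell\le1$, the hypothesis holds with $r=5/4$. It therefore holds with $r=1/2$, and then with $r=0$. Thus, uniformly in $s$,
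$$
e_\ell\le C,\qquad v_\ell\le C\delta^2. \tag{4.8}
$$

*Step 4. Averaging over the shift.* Point evaluations do not belong to $\mathcal C$, but their averages do. For smooth $g\colon[0,\delta]\times\mathbb R^{3n}\to\mathbb R$, define
$$
\mathcal Tg(m)=\frac1\delta\int_0^\delta g(s,y^s)\,ds,\qquad y^s=\big(m(s+i\delta)\big)_{i<n}.
$$
Then $\mathcal Tg\in\mathcal C$, and $\mathcal D\mathcal Tg(m)(s+i\delta)=\delta^{-1}R_ig(s,y^s)$. Consequently,
$$
\mathbb E|\mathcal Tg|^2\le\frac1\delta\int_0^\delta\mathbb E|g(s,y^s)|^2\,ds,\qquad
\mathbb E\|\mathcal D\mathcal Tg\|^2=\frac1\delta\int_0^\delta\frac1\delta\sum_i\mathbb E|R_ig(s,y^s)|^2\,ds.
$$
By density, $\mathcal T$ extends to a bounded map from $L^2(0,\delta;H^1((\mathbb S^2)^n))$ to $\mathbb D$, with the same formulas.

Let $g(s,\cdot)$ be the function $f_\ell$ for the shift $s$. For continuous $\psi$, the quantity $\mathbb E[g(s,y^s)\psi(y^s)]=\mathbb E[F\psi(y^s)]$ is continuous in $s$. Together with (4.8), this shows that $s\mapsto g(s,\cdot)$ is bounded and weakly continuous in $H^1$, hence measurable.

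By (4.8), the functions $F_\ell=\mathcal Tg$ are bounded in $\mathbb D$ and satisfy $\mathbb E|F_\ell-F|^2\le C\delta^2$. Weak compactness gives $F\in\mathbb D$. The uniqueness of weak gradients gives $\mathcal DF=Z$. ∎

## 5. Proof of Theorem 3.1 for the semi-discrete scheme

### 5.1. Generator and tightness

The operator $\sum_{a=1}^3(\Sigma(u)e_a\cdot\nabla)^2$ on $\mathbb S^2$, with $e_a$ the standard basis, commutes with rotations. By (2.1), it has the same principal part as $\gamma\Delta_{\mathbb S^2}$. The difference is a rotation-invariant vector field and hence vanishes.

Since $\mathcal D_h\mathcal E=-m\times H_h(m)$ at the nodes, the generator of (3.2) is $\mathcal L_h=\mathcal L_h^s+\mathcal L_h^a$ with
$$
\mathcal L_h^sF=\alpha\gamma\Big(\vartheta\sum_j\beta_j^{-1}\Delta_jF-\langle\mathcal D_h\mathcal E,\mathcal D_hF\rangle_h\Big),\qquad
\mathcal L_h^aF=-\gamma\langle\mathcal D_h\mathcal E,m\times\mathcal D_hF\rangle_h.
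$$
For $F\in C^2(\mathcal M_h)$, the process $M_h^F(t)=F(m_h(t))-F(m_h(0))-\int_0^t\mathcal L_hF(m_h)\,ds$ is a martingale. Its quadratic variation is $\sigma^2\gamma\int_0^t\|\mathcal D_hF(m_h)\|_h^2\,ds$.

**Lemma 5.1.** *For $F\in C^2(\mathcal M_h)$ and $G\in C^1(\mathcal M_h)$,*
$$
-\mathbb E_{\mu_h}[G\,\mathcal L_hF]=\mathfrak a_h(F,G):=\gamma\vartheta\,\mathbb E_{\mu_h}\langle\alpha\,\mathcal D_hF+m\times\mathcal D_hF,\ \mathcal D_hG\rangle_h.
$$
*Moreover, $\mu_h$ is invariant, and the time reversal of the stationary solution has the generator $\mathcal L_h^s-\mathcal L_h^a$.*

*Proof.* For a $C^1$ field of nodal vectors $Y$, integration by parts on each sphere gives
$$
\mathbb E_{\mu_h}\langle\mathcal D_h\mathcal E,Y\rangle_h=\vartheta\,\mathbb E_{\mu_h}\sum_jR_j\cdot Y_j.
$$
Choose $Y=G(\alpha\mathcal D_hF+m\times\mathcal D_hF)$. We have $R_j\cdot R_jF=\Delta_jF$. We also have $R_j\cdot(m_j\times R_jF)=0$, because the surface curl of a gradient vanishes. This proves the identity.

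The choice $G=1$ gives invariance. The two terms of $\mathfrak a_h$ show that $\mathcal L_h^s$ is symmetric and $\mathcal L_h^a$ is antisymmetric in $L^2(\mu_h)$. ∎

Until the last paragraph of this section, $m_h$ denotes the stationary solution of (3.2).

**Lemma 5.2.** *For $2\le p<\infty$ and $|t-s|\le1$,*
$$
\|m_h(t,x)-m_h(s,x')\|_{L^p(\mathbb P)}\le C_p\big(|t-s|^{1/4}+|x-x'|^{1/2}\big).
$$

*Proof.* The bound in space follows from (4.1), since $\mu_h\le C\nu_h$. Let $\tau=t-s>0$ and $F(m)=\langle m,\phi\rangle$ with $\phi\in H^1$. Subtracting the Itô formulas for the process and its time reversal cancels $\mathcal L_h^sF$:
$$
F(m_h(t))-F(m_h(s))=\int_s^t\mathcal L_h^aF(m_h)\,dr+\tfrac12(M-\widehat M).
$$
Here $M$ and $\widehat M$ are increments of a forward and a backward martingale. Both have quadratic variation at most $C\tau\|\phi\|^2$.

Moreover, $\mathcal L_h^aF=\gamma\big(B_h(P_h\phi)+\langle\mathcal D_hV,P_h\phi\rangle_h\big)$. The nodal values of $P_h\phi$ are local averages of $\phi$, so $\|P_h\phi\|_{H^1}\le C\|\phi\|_{H^1}$. By (4.1), stationarity, and Burkholder's inequality,
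$$
\|\langle m_h(t)-m_h(s),\phi\rangle\|_{L^p(\mathbb P)}\le C_p\big(\tau^{1/2}\|\phi\|+\tau\|\phi\|_{H^1}\big).
$$
Let $\phi$ be a unit vector times a mollifier of width $\varepsilon$ at $x$. Together with the bound in space, this gives
$$
\|m_h(t,x)-m_h(s,x)\|_{L^p(\mathbb P)}\le C_p\big(\varepsilon^{1/2}+\tau^{1/2}\varepsilon^{-1/2}+\tau\varepsilon^{-3/2}\big).
$$
Choose $\varepsilon=\tau^{1/2}$. ∎

### 5.2. Convergence of the resolvents

Set $\mathfrak b(F,G)=\mathbb E_\mu[FG]+\mathfrak a(F,G)$, and define $\mathfrak b_h$ analogously. For $G\in\mathcal C$, let
$$
U=(1-\mathcal L)^{-1}G,\qquad U_h=(1-\mathcal L_h)^{-1}G.
$$
By elliptic regularity and the maximum principle, $U_h\in C^2(\mathcal M_h)$ and $|U_h|\le\sup_{\mathbb X}|G|$.

**Lemma 5.3.** *For all $F\in\mathcal C$, we have $\mathfrak b_h(U_h-F,U_h-F)\to\mathfrak b(U-F,U-F)$ as $h\to0$.*

*Proof.* By Lemma 5.1, $\mathfrak b_h(U_h,F)=\mathbb E_{\mu_h}[GF]$ for all $F\in C^1(\mathcal M_h)$. The choice $F=U_h$ bounds $\mathbb E_{\mu_h}\|\mathcal D_hU_h\|_h^2$. Hence Lemma 4.2 applies along a subsequence. By Proposition 4.3, the resulting function $\widetilde U$ lies in $\mathbb D$, and the resulting field is $\mathcal D\widetilde U$.

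The density $d\mu_h/d\nu_h$ at $\mathbf m_h$ converges boundedly to $d\mu/d\nu$ at $\mathbf m$. With (4.4), this gives, for all $F\in\mathcal C$,
$$
\mathfrak b_h(U_h,F)\to\mathfrak b(\widetilde U,F),\qquad\mathfrak b_h(F,U_h)\to\mathfrak b(F,\widetilde U),\qquad\mathfrak b_h(F,F)\to\mathfrak b(F,F).
$$
Thus $\mathfrak b(\widetilde U,F)=\mathbb E_\mu[GF]$ for all $F\in\mathcal C$. Since $\widetilde U\in\mathbb D$, it follows that $\widetilde U=U$, independently of the subsequence. Finally,
$$
\mathfrak b_h(U_h,U_h)=\mathbb E_{\mu_h}[GU_h]\to\mathbb E_\mu[GU]=\mathfrak b(U,U).
$$
Expanding the quadratic form proves the claim. ∎

### 5.3. Uniqueness, existence, and convergence

*Proof of Theorem 3.1. Step 1: Uniqueness.* Let $m$ be an energy solution with filtration $(\mathcal F_t)$. By Definition 2.1(i)–(ii), the map $F\mapsto M^F(t)$ is continuous from $\mathbb D$ to $L^2(\mathbb P)$. Hence $M^F$ is a martingale for all $F\in\mathbb D$.

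Let $G$ be bounded and continuous, let $\lambda>0$, and set $F=(\lambda-\mathcal L)^{-1}G$. Then $\mathcal LF=\lambda F-G\in L^2(\mu)$. For a bounded $\mathcal F_s$-measurable variable $\Psi$, define
$$
u(t)=\mathbb E[\Psi F(m(s+t))],\qquad g(t)=\mathbb E[\Psi G(m(s+t))].
$$
Both functions are bounded, and the martingale property gives $u'=\lambda u-g$. Therefore
$$
\int_0^\infty e^{-\lambda t}g(t)\,dt=u(0)=\int_0^\infty e^{-\lambda t}\,\mathbb E\big[\Psi\,(e^{t\mathcal L}G)(m(s))\big]\,dt.
$$
Both integrands are continuous. The uniqueness of Laplace transforms yields
$$
\mathbb E[G(m(s+t))\mid\mathcal F_s]=(e^{t\mathcal L}G)(m(s)).
$$
By Definition 2.1(i), this extends to all $G\in L^2(\mu)$. Hence $m$ is Markov, and its initial law determines all finite-dimensional distributions.

*Step 2: Existence and convergence for $\rho=1$.* By Lemma 5.2 and Kolmogorov's criterion, the laws of $m_h$ are tight in $C([0,\infty);\mathbb X)$. Let $m$ be a limit point. It has the stated Hölder regularity and is stationary with marginal $\mu$. In particular, Definition 2.1(i) holds.

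Let $G,U,U_h$ be as in Section 5.2. For a function $F$ and a path $w$, set
$$
\Phi_t^F(w)=F(w(t))-F(w(0))-\int_0^t(F-G)(w(s))\,ds.
$$
Then $\Phi_t^{U_h}(m_h)=M_h^{U_h}(t)$ is a martingale with second moment $2t\,\mathfrak a_h(U_h,U_h)$.

For $F\in\mathcal C$, the functional $\Phi_t^F$ is bounded and continuous. By stationarity and Lemma 5.3,
$$
\limsup_{h\to0}\|\Phi_t^{U_h}(m_h)-\Phi_t^F(m_h)\|_{L^2(\mathbb P)}+\|\Phi_t^U(m)-\Phi_t^F(m)\|_{L^2(\mathbb P)}\le C(1+t)\|U-F\|_{\mathbb D}. \tag{5.1}
$$
The right-hand side can be made arbitrarily small. We may therefore pass to the limit in first and second moments of $M_h^{U_h}$, multiplied by bounded continuous functionals of the path. This shows that $\Phi_t^U(m)$ is a martingale with second moment at most $Ct\|U\|_{\mathbb D}^2$.

Solving the definition of $\Phi_t^U$ for the integral of $G$, we obtain
$$
\Big\|\int_0^tG(m(s))\,ds\Big\|_{L^2(\mathbb P)}\le C(1+t)\|U\|_{\mathbb D}\le C(1+t)\|G\|_{\mathbb D^*}.
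$$
Since $\mathcal C$ is dense in $L^2(\mu)$, Definition 2.1(ii) holds.

The set $(1-\mathcal L)^{-1}\mathcal C$ is dense in $\mathbb D$, and $M^U=\Phi^U(m)$ is a martingale for each of its elements. By continuity, Definition 2.1(iii) holds. Hence $m$ is an energy solution. By Step 1, the whole family $m_h$ converges.

*Step 3: Quadratic variation.* Let $F(m)=\langle m,\phi\rangle$. Choose $G\in\mathcal C$ such that $\|U-F\|_{\mathbb D}$ is small. By Lemma 5.3,
$$
\limsup_{h\to0}\mathbb E|M_h^F(t)-M_h^{U_h}(t)|^2=2t\limsup_{h\to0}\mathfrak a_h(F-U_h,F-U_h)\le Ct\|F-U\|_{\mathbb D}^2.
$$
Similarly, $M^F(t)-M^U(t)$ is small in $L^2(\mathbb P)$. Together with (5.1) and (4.4), this lets us pass to the limit in the martingale property of
$$
M_h^F(t)^2-\sigma^2\gamma\int_0^t\|\mathcal D_hF(m_h)\|_h^2\,ds.
$$
Since $\mathcal DF=m\times\phi$, part (ii) follows for $\rho=1$.

*Step 4: General $\rho$.* Multiply the law of the stationary solution by $\rho(m(0))$. This weight is bounded and $\mathcal F_0$-measurable. It therefore preserves the conditions of Definition 2.1, the regularity, and part (ii).

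The law of the solution of (3.2) with datum $m_h^0$ arises from the stationary law through the weight $\rho(m_h(0))/\int\rho\,d\mu_h$. Since $\rho$ is bounded and $\mu$-almost everywhere continuous, the weighted laws converge. This proves part (iii). ∎

## 6. Proof of Theorem 3.3 for the midpoint scheme

### 6.1. Well-posedness

*Proof of Theorem 3.3(i).* We use the constraint-preserving iteration of [Bar06, DPPR22], with the noise placed in its linear part. Write $\eta=m_h^{i+1/2}$ and $\Delta W=W_h^{i+1}-W_h^i$. Because of the lumping, (3.3) is equivalent to the nodal equations
$$
\eta_j+\eta_j\times a_j(\eta)=m_j^i,\qquad a(\eta)=\tfrac k2H_h(\eta)+\tfrac\sigma2\Delta W+\alpha m_h^i. \tag{6.1}
$$
Given $\eta$, let $\eta'$ be the unique solution of the linear equations $\eta_j'+\eta_j'\times a_j(\eta)=m_j^i$. Multiplication by $\eta_j'$ shows that $|\eta_j'|\le1$.

For two inputs $\eta$ and $\zeta$, subtract the equations and multiply by $\eta_j'-\zeta_j'$. By (3.1),
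$$
|\eta_j'-\zeta_j'|\le|a_j(\eta)-a_j(\zeta)|\le Ckh^{-2}\|\eta-\zeta\|_\infty.
$$
For small $c_0$, the map $\eta\mapsto\eta'$ is thus a contraction, regardless of $\Delta W$. Its fixed point is adapted, being a limit of adapted iterates. Finally, (6.1) gives $\eta_j\cdot(m_j^{i+1}-m_j^i)=0$, and hence $|m_j^{i+1}|=|m_j^i|=1$. ∎

### 6.2. Convergence

A direct comparison with (3.2) by Gronwall's lemma would lose a factor $e^{CT/h^2}$. Instead, we steer a solution of (3.2) towards the output of the scheme and show that the control barely changes its law.

*Proof of Theorem 3.3(ii).* Set $\kappa=k/h^2$ and $\varepsilon=(k/h)^{1/2}$. For small $h$, we have $k\le h^5$, and hence $h\kappa=\varepsilon^2\le\kappa\le\varepsilon$. Let $\mathbb E_i$ be the conditional expectation given the past up to $t_i$, and write $[\![u]\!]=(\mathbb E_i\|u\|_h^2)^{1/2}$.

The Itô drift of (3.2) is
$$
b_j(m)=\Sigma(m_j)H_h(m)_j+\frac{\sigma^2}{2\beta_j}\sum_{a=1}^3\Sigma'(m_j)[\Sigma(m_j)e_a]\,e_a.
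$$
By (3.1), we have $\|b(u)\|_\infty\le Ch^{-2}$ and $\|b(u)-b(v)\|_h\le C_0h^{-2}\|u-v\|_h$ on $\mathcal M_h$.

*Step 1: Expansion of the scheme.* Write $X^i=m_h^i$ and $Q=kH_h(\eta)+\sigma\Delta W$. At each node, (3.3) reads $X^{i+1}-X^i=\Sigma(\eta)Q$, where $\eta=(X^i+X^{i+1})/2$. Taylor's formula gives, node by node,
$$
X^{i+1}-X^i=\Sigma(X^i)Q+\tfrac12\Sigma'(X^i)[\Sigma(X^i)Q]\,Q+O(|Q|^3).
$$
We have $|Q_j-\sigma\Delta W_j|\le C\kappa$, and all conditional $L^p$ norms of $Q_j$ are $O(\varepsilon)$. Moreover, $[\![kH_h(\eta)-kH_h(X^i)]\!]\le C\kappa\varepsilon$. It follows that
$$
X^{i+1}=X^i+kb(X^i)+\sigma\Sigma(X^i)\Delta W+N^i+r^i, \tag{6.2}
$$
$$
\mathbb E_iN^i=0,\qquad[\![N^i]\!]\le C\varepsilon^2,\qquad[\![r^i]\!]\le C\kappa\varepsilon. \tag{6.3}
$$
Here $N^i$ is the centered part of the term that is quadratic in $\Delta W$.

*Step 2: The controlled process.* Let $\Lambda=4(C_0+2)h^{-2}$ and $\Pi_y=I-y\otimes y$. Let $J$ be the least integer with $t_J\ge T$. Starting from $Y(0)=X^0$, solve on each interval $[t_i,t_{i+1}]$ the equations
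$$
dY_j=\big(b_j(Y)+1_{\{i<\tau\}}\Lambda\,\Pi_{Y_j}X_j^i\big)\,dt+\sigma\Sigma(Y_j)\,dW_j.
$$
Here $e^i=X^i-Y(t_i)$, and $\tau$ is the first index with $\|e^i\|_h>h$, or $J$ if this is smaller. The added drift is tangential, so $Y$ stays in $\mathcal M_h$.

On each interval, the drift is bounded and Lipschitz continuous with constants $Ch^{-2}$. Hence $[\![Y(t)-Y(t_i)]\!]\le C\varepsilon$. On $\{i<\tau\}$, it follows that $Y$ satisfies (6.2)–(6.3) with the additional term $k\Lambda\Pi_{Y(t_i)}e^i$.

On the same event, $|e_j^i|^2\le h^2/\beta_j\le2$. The unit vectors $X_j^i$ and $Y_j(t_i)$ therefore form an angle of at most $\pi/2$, so that $|\Pi_{Y_j(t_i)}e_j^i|^2\ge|e_j^i|^2/2$. If $k\Lambda\le1$, we obtain
$$
\|e^i-k\Lambda\Pi_{Y(t_i)}e^i\|_h\le(1-k\Lambda/4)\|e^i\|_h.
$$
Subtracting the two expansions gives
$$
\|\mathbb E_ie^{i+1}\|_h\le(1-2\kappa)\|e^i\|_h+C\kappa\varepsilon,\qquad
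[\![e^{i+1}-\mathbb E_ie^{i+1}]\!]^2\le Ch\kappa\|e^i\|_h^2+C\kappa\varepsilon^2.
$$
For small $h$, we conclude that, on $\{i<\tau\}$,
$$
\mathbb E_i\|e^{i+1}\|_h^2\le(1-\kappa)\|e^i\|_h^2+C\kappa\varepsilon^2.
$$
Summation over $i<\tau$ yields
$$
\mathbb E\|e^\tau\|_h^2+\kappa\,\mathbb E\sum_{i<\tau}\|e^i\|_h^2\le CJ\kappa\varepsilon^2\le C_T\,k/h^3. \tag{6.4}
$$
By Chebyshev's inequality, $\|e^\tau\|_h\le h$ outside an event of probability $C_Tk/h^5$. Outside this event, $\tau=J$ and
$$
\max_{i\le J}\|X^i-Y(t_i)\|_\infty\le\sqrt{2h}. \tag{6.5}
$$

*Step 3: Cost of the control.* By (2.1), $\Sigma(y)$ maps the tangent plane at $y$ onto itself and scales lengths by $\sqrt\gamma$. The added drift therefore equals $\sigma\Sigma(Y_j)u_j$ for a bounded adapted control $u$ with
$$
|u_j(t)|\le C\Lambda\,1_{\{i<\tau\}}|X_j^i-Y_j(t)|\qquad\text{for }t\in[t_i,t_{i+1}).
$$
Thus $Y$ solves (3.2) with $W_h$ replaced by $W_h+\int u\,dt$. By Girsanov's theorem, the relative entropy of the law of $Y$ with respect to the law of $m_h$ on $[0,t_J]$ is at most
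$$
\frac12\,\mathbb E\int_0^{t_J}\|u\|_h^2\,dt
\le C\Lambda^2\Big(k\,\mathbb E\sum_{i<\tau}\|e^i\|_h^2+t_J\varepsilon^2\Big)\le C_T\,k/h^5,
$$
where we used (6.4).

By Pinsker's inequality, the total variation distance between the two laws tends to zero. Theorem 3.1(iii) then shows that $Y$ converges in law to the energy solution. In particular, the paths of $Y$ are equicontinuous in probability. Together with (6.5), this gives $\sup_{t\le T}\|m_{hk}(t)-Y(t)\|_\infty\to0$ in probability. Hence $m_{hk}$ has the same limit in law. ∎
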